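\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Transversely holomorphic foliations]{On transversely holomorphic foliations\\ of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
\begin{quote}
{\footnotesize We prove that every closed simply connected manifold of dimension $4k+3\geq11$, and every homotopy seven-sphere, carries a transversely holomorphic foliation of complex codimension one. In particular, a sphere of dimension $n\geq3$ carries such a foliation if and only if $n\equiv3\pmod4$.}
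\end{quote}

\section*{Introduction}

A \emph{transversely holomorphic foliation} is the same thing as a \emph{co-CR structure}, which is one of the two structures underlying a regular generalized complex manifold \cite{OP}. In complex codimension one, these foliations are classified on closed three-manifolds \cite{Bru,Ghy}. A closed orientable four-manifold has one exactly when it has a generalized complex structure of odd type \cite{CN}. In higher dimensions the existence problem is open, and examples are hard to construct (see \cite{Asu}).

The smooth problem, by contrast, was solved by Thurston \cite{Thu}. For instance, a closed orientable manifold of dimension $4k+3$ has two independent vector fields \cite{Tho}, and hence a smooth foliation of codimension two. Thurston's local modifications are not available in the transversely holomorphic setting, where one compact leaf with finite holonomy forces all the leaves to be compact \cite{Bru-stab}.

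The first test case is that of spheres. Ito and Sc\'ardua asked whether a holomorphic foliation of codimension one can be transverse to the unit sphere of $\C^r$, $r\geq3$, and they excluded this for $r$ odd \cite[Question 1]{IS}. As far as we know, even the intrinsic question has remained open: does any sphere of dimension greater than three carry a transversely holomorphic foliation of complex codimension one?

In this paper we determine the spheres which do (Corollary \ref{cor:spheres}). More generally, we construct such a foliation on every closed simply connected manifold of dimension $4k+3\geq11$ (Theorem \ref{thm:main}).

Ornea and Pantilie \cite{OP} consider these structures and their holomorphic maps, defined by the condition that the differential respects the co-CR structures. We use two features of foliations, which can be phrased in terms of this notion:

\quad$\bullet$ a map transverse to the leaves of a co-CR structure is holomorphic with respect to a co-CR structure, of the same corank, pulled back to its domain;

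\quad$\bullet$ the condition puts no restriction along the leaves, so a co-CR manifold can be cut and reglued by a diffeomorphism preserving its local first integrals.

The first reduces the problem to finding two open books with transverse pages. Together with Cerf's theorem, the second lets us change the monodromy of an open book at will, provided its page lies in a one-parameter family of simply connected pieces of leaves. The rest of the work consists in finding such pages. Its closest antecedents are the codimension one foliations of spheres of Lawson, Durfee and Tamura \cite{Law,Dur,Tam}, built from open books with fibred binding, and the open book theorems of Winkelnkemper and Quinn \cite{Win,Qui}.

In Section \ref{s:coCR} we make the two features precise (Propositions \ref{prop:pair} and \ref{prop:reglue}). In Section \ref{s:pages} we list the theorems of differential topology that we use, and we show how to complete a hypersurface to a page (Proposition \ref{prop:complete}).

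In Section \ref{s:adm} we introduce \emph{admissible} pages and give the main construction (Theorem \ref{thm:key}). This already settles the case of homotopy seven-spheres (Corollary \ref{cor:seven}).

In Section \ref{s:thick} we produce an admissible page which contains the homotopy type of a given manifold up to the middle dimension (Proposition \ref{prop:low}). The main theorem is deduced in Section \ref{s:main}, where we also say what is left open.

\section{Co-CR structures and pairs of open books} \label{s:coCR}

Throughout, manifolds are smooth and orientable, corners are rounded, $I=[0,1]$, and $S^1$ is the unit circle of $\C$.

A \emph{co-CR structure} on $M$ is an involutive complex subbundle $\mathcal E\subseteq T^{\C}M$ with $\mathcal E+\overline{\mathcal E}=T^{\C}M$. A map $\varphi:(M,\mathcal E)\to(M',\mathcal E')$ is \emph{holomorphic} if $d\varphi(\mathcal E)\subseteq\mathcal E'$ (see \cite{OP}). By the complex Frobenius theorem \cite{Nir}, the co-CR structures of corank one are the transversely holomorphic foliations of complex codimension one. The kernel of a complex one-form $\theta$ is such a structure if $\theta\wedge d\theta=0$ and $\theta\wedge\overline\theta$ is nowhere zero. An example is the kernel $\mathcal E_\lambda$ of $z_1dz_0-\lambda z_0dz_1$ on $\C^2\setminus\{0\}$, where $\lambda\neq0$.

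\begin{defn}
A \emph{transverse pair} (of open books) on a closed manifold $M$ consists of closed submanifolds $B_0,B_1$ of codimension two, possibly empty, with disjoint tubular neighbourhoods $B_j\times D^2$, and maps $p_j:M\setminus B_j\to S^1$, such that:

(i) $(p_0,p_1)$ is a submersion on $M\setminus(B_0\cup B_1)$;

(ii) on $B_j\times D^2$ we have $p_j(x,z)=z/|z|$ and $p_{1-j}(x,z)=b_j(x)$, where $b_j:B_j\to S^1$ is a submersion.
\end{defn}

\begin{prop} \label{prop:pair}
Suppose that $M$ has a transverse pair. Then there is a map $(f_0,f_1):M\to\C^2\setminus\{0\}$ such that, for every $\lambda\in\C\setminus\R$, the form
$$\theta=f_1\,df_0-\lambda f_0\,df_1$$
defines a co-CR structure of corank one. With respect to this structure and $\mathcal E_\lambda$, the map is holomorphic.
\end{prop}

\begin{proof}
Choose $\rho:I\to I$, positive away from $0$, with $\rho(r)=r$ near $0$ and $\rho=1$ near $1$. Put $f_j=\rho(|z|)p_j$ on $B_j\times D^2$ and $f_j=p_j$ elsewhere. As $\theta$ is the pull-back of a holomorphic form on $\C^2$, we have $\theta\wedge d\theta=0$.

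It remains to check that $\theta$ maps each tangent space onto $\C$. Along $B_0$ and $B_1$ it equals $f_1dz$ and $-\lambda f_0dz$, respectively. Near any other point, write $p_j=e^{i\alpha_j}$. By (i) and (ii), there are tangent vectors $X_0,X_1$ which annihilate $|f_0|$ and $|f_1|$ and satisfy $d\alpha_j(X_k)=\delta_{jk}$. On them $\theta/(f_0f_1)$ takes the values $i$ and $-i\lambda$, which are independent over $\R$.
\end{proof}

\begin{exm}
An open book on a closed manifold $Y$ and the projection onto $S^1$ form a transverse pair on $S^1\times Y$. Every closed orientable three-manifold $Y$ has an open book. So, by \cite[Theorem 1.1]{CN}, $S^1\times Y$ has a (twisted) generalized complex structure of type one.
\end{exm}

Cerf's theorem \cite{Cer} states that, if $V$ is compact and simply connected with $\dim V\geq5$, then the group of diffeomorphisms of $V\times I$ equal to the identity near $V\times\{0\}\cup\partial V\times I$ is connected.

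\begin{prop} \label{prop:reglue}
Let $M$ have dimension $n\geq7$ and a transverse pair. Let $V$ be a compact simply connected $(n-2)$-manifold. Suppose that $V\times[-\varepsilon,\varepsilon]$ is embedded in $M\setminus(B_0\cup B_1)$ so that $(p_0,p_1)(x,s)=(1,e^{is})$.

If $M$ is cut along this hypersurface and reglued by a diffeomorphism $h$ equal to the identity near its boundary, then the resulting manifold has a transverse pair.
\end{prop}

\begin{proof}
Identify $[-\varepsilon,\varepsilon]$ with $I$. Join the identity to $h$ by a path $h_t$ in the group of Cerf's theorem. The restrictions $g_t$ of $h_t$ to $V\times\{1\}$ form a loop, which we take to be constant near $t=0,1$. Put $G_t(x,s)=(g_{ts}(x),s)$. Then $h_t\circ G_t^{-1}$ fixes the whole boundary of $V\times I$. So $h$ is isotopic to $G_1$ relative to the boundary, and we may reglue by $G_1$ instead.

Choose a bicollar of the hypersurface by the flow of a vector field $X$ with $d\alpha_0(X)=1$ and $d\alpha_1(X)=0$. As $G_1$ preserves $p_1$, the map $(p_0,p_1)$ is still a smooth submersion after the regluing. Nothing changes near $B_0\cup B_1$.
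\end{proof}

\section{Pages of open books} \label{s:pages}

By a \emph{$k$-handlebody} we mean a manifold obtained from a disc by attaching finitely many handles of indices between $2$ and $k$. It is simply connected. It has a \emph{spine}, that is, a complex of dimension at most $k$ in its interior, into any neighbourhood of which any compact subset of the interior can be moved by an ambient isotopy. Boundary connected sums are denoted by $\bs$.

We use general position, the Whitney trick and Smale's theory of handle decompositions \cite{Sma} freely. We also use the following results.

\smallskip
(A) \cite{Sma} A compact simply connected manifold of dimension $D\geq6$, with simply connected boundary and the homotopy type of a complex of dimension $k\leq D-3$, is a $k$-handlebody.

(B) (See \cite{Wal}.) Let $K$ be a finite complex of dimension at most $k$, with one $0$-cell and no $1$-cells. Let $\xi$ be a stable vector bundle on $K$, and let $D\geq2k$. Then $K$ is homotopy equivalent to a $k$-handlebody of dimension $D$ with stable tangent bundle $\xi$.

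(C) (\cite{Hir} and general position.) Let $U$ be a compact $D$-manifold with handles of index at most $k$. If $D\geq2k+1$, then a map from $U$ to a $D$-manifold, covered by a stable isomorphism of tangent bundles, is homotopic to an embedding. If $D\geq2k+2$, then two such embeddings with homotopic differentials are isotopic.

(D) (Stallings, Wall \cite{Wal}.) Let $X$ be a finite complex of dimension at most $k\leq D-3$, and let $X\to T$ be a $(2k-D+1)$-connected map to a manifold of dimension $D\geq6$. Then the map is homotopic to a homotopy equivalence onto a compact submanifold $A\subseteq\Int T$ of codimension zero, with $\partial A$ connected and $\pi_1(\partial A)=\pi_1(A)$.

(E) (Browder--Levine \cite{BL}.) Let $A$ be a compact connected manifold of dimension at least six, with finitely generated homotopy groups. Let $b:A\to S^1$ induce an isomorphism on $\pi_1$ and restrict to a bundle projection on $\partial A$. Then $b$ is homotopic, relative to $\partial A$, to a bundle projection.
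\smallskip

A compact manifold $P$ with nonempty boundary is a \emph{page} of $M$ if $M$ is obtained from $\partial(P\times D^2)$ by cutting along $P\times\{1\}$ and regluing by a diffeomorphism equal to the identity near $\partial P$. If $P$ and $P'$ are pages of $M$ and $M'$, then $P\bs P'$ is a page of $M\#M'$.

\begin{lem}[cf.\ \cite{Win}] \label{lem:h}
{\rm (i)} Let $W$ be a compact simply connected manifold of dimension $D\geq6$, with simply connected boundary. Let $P\subseteq\partial W$ be a $(D-4)$-handlebody of dimension $D-1$, with $H_*(W,P)=0$. Then $(W,P)\cong(P\times I,P\times\{0\})$.

{\rm (ii)} Let $M=W_-\cup W_+$, glued along their common boundary. If $(W_-,P)$ and $(W_+,P)$ are as in {\rm (i)}, for the same $P$, then $P$ is a page of $M$.
\end{lem}

\begin{proof}
By general position $\partial W\setminus P$ is simply connected, so (i) is the relative $h$-cobordism theorem. In (ii), $M$ is therefore the union of two copies of $P\times I$. They are glued by the identity along $P\times\{0\}$, and by some diffeomorphism along the rest of the boundary, which is another copy of $P$.
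\end{proof}

From now on $n\geq7$. An $(n-1)$-manifold is \emph{elementary of degree $a$}, where $3\leq a\leq n-4$, if it is the disc bundle of a vector bundle over $S^a$ with a nowhere zero section. It has an orientation reversing diffeomorphism. In degree three the bundle is trivial.

\begin{exm} \label{exm:hopf}
Let $a,b\geq3$ and $a+b=n-1$. Take standard spheres $S^a,S^b\subseteq S^n$ with linking number one. Thicken them to hypersurfaces, using the standard framings, and join these by a band. We obtain
$$P_{a,b}=(S^a\times D^b)\bs(S^b\times D^a)\subseteq S^n.$$
By Alexander duality, pushing $P_{a,b}$ into its complement induces an isomorphism in homology. So $P_{a,b}$ is a page of $S^n$, by Lemma \ref{lem:h}(ii) with $W_+=P_{a,b}\times I$.
\end{exm}

The next lemma is a form of the vanishing of odd-dimensional surgery obstructions (cf.\ \cite{KM}).

\begin{lem} \label{lem:lagr}
Let $L_\pm$ be Lagrangian direct summands of a unimodular skew-symmetric lattice $H$. After adding to $(H;L_-,L_+)$ enough copies of $(\Z e\oplus\Z f;\Z e,\Z f)$, where $e\cdot f=1$, there is a Lagrangian complementary to both $L_-$ and $L_+$.
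\end{lem}

\begin{proof}
The integral symplectic group acts transitively on Lagrangians, and it is a quotient of the mapping class group. So the triple comes from a Heegaard splitting of a closed orientable three-manifold. This manifold has an open book with planar page $S$ \cite[Section 10K]{Rol}. In the Heegaard splitting formed by two pages, $H_1(S)$ is a common Lagrangian complement. By the Reidemeister--Singer theorem the two splittings have a common stabilization. Each stabilization adds one copy of the stated triple, which has the common complement $\Z(e+f)$.
\end{proof}

\begin{prop}[cf.\ \cite{Win,Qui}] \label{prop:complete}
Let $M$ be closed and simply connected, of dimension $n=2m+1\geq7$ with $m$ odd. Let $P\subseteq M$ be an $(n-4)$-handlebody of dimension $n-1$, with zero intersection form on $H_m(P)$. Suppose that both push-offs $P\to M\setminus P$ induce isomorphisms on $\pi_j$ for $j\leq m-1$.

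Then the boundary connected sum of $P$ with some elementary manifolds of degree $m$ is a page of $M$.
\end{prop}

\begin{proof}
Cutting $M$ along $P$ gives a simply connected cobordism $W$, relative to $\partial P$, between two copies $P_\pm$ of $P$. We have $H_j(W,P_\pm)=0$ for $j\leq m-1$ and so, by duality, $H^j(W,P_\pm)=0$ for $j\geq m+2$. Hence $W$ has a decomposition with handles of indices $m$ and $m+1$ only. Let $\Sigma$ be the middle level. The closed hypersurface $P\cup\Sigma$ splits $M$ into two parts $W_\pm$, each obtained from $P\times I$ by attaching $m$-handles.

The attaching spheres are null-homotopic, by the hypothesis on $\pi_{m-1}$, so they form a trivial link. Thus, in two ways, $\Sigma$ is the connected sum of $P$ and of $S^m$-bundles over $S^m$ with sections. In both descriptions $H_m(P)$ is the radical of the intersection form of $\Sigma$. The quotient $H$ of $H_m(\Sigma)$ by the radical is unimodular and is generated by spherical classes. The belt spheres span Lagrangians $L_\pm\subseteq H$, with $H/L_\pm=H_m(W_\pm,P)$.

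Introducing a cancelling pair of handles adds one copy of the triple of Lemma \ref{lem:lagr}. So we may assume that $L_\pm$ have a common Lagrangian complement. By the Whitney trick, a basis of it is represented by disjoint embedded spheres in $\Sigma$. Their normal Euler numbers vanish, so their tubular neighbourhoods are elementary. Join these to $P$ by bands in $\Sigma$. The result $P^*$ satisfies $H_*(W_\pm,P^*)=0$, and Lemma \ref{lem:h}(ii) applies.
\end{proof}

\begin{cor} \label{cor:A1}
A homotopy sphere of dimension $2m+1\geq7$, with $m$ odd, has a page which is elementary of degree $m$.
\end{cor}

\begin{proof}
In the preceding proof take $P$ to be a disc, and use exactly one cancelling pair of handles and the complement $\Z(e+f)$.
\end{proof}

\section{Admissible pages} \label{s:adm}

A \emph{fibred piece} is a compact $(n-2)$-manifold $A$ endowed with:

\quad$\bullet$ a bundle projection $b:A\to S^1$ whose fibre $N=b^{-1}(1)$ is an $(n-5)$-handlebody, with a chosen spine $\Gamma$;

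\quad$\bullet$ a \emph{framed section}, that is, a fibre preserving embedding $S^1\times D^{n-4}\subseteq\partial A$.

We denote by $Q=A\cup(D^2\times D^{n-4})$ the result of attaching a $2$-handle along the framed section. It is simply connected, and $H_j(Q)=H_j(A)$ for $j\geq2$.

\begin{defn}
An $(n-4)$-handlebody $P$ of dimension $n-1$ is \emph{admissible} if, for some fibred piece, it embeds in $(\Int Q\setminus\Gamma)\times\R$ so that the projection $P\to Q$ is a homotopy equivalence.
\end{defn}

The disc is admissible. The \emph{sum} of two fibred pieces is obtained by gluing them, fibrewise, along one half of each framed section. The two remaining halves form the new framed section. For the sum we have $N=N_1\bs N_2$ and $Q=Q_1\bs Q_2$, and $\Gamma$ is the union of $\Gamma_1$, $\Gamma_2$ and an arc.

\begin{lem} \label{lem:sum}
Let $P_i\subseteq(\Int Q_i\setminus\Gamma_i)\times\R$, $i=1,2$, be $(n-4)$-handlebodies of dimension $n-1$. Then $P_1\bs P_2$ embeds in $(\Int Q\setminus\Gamma)\times\R$, with projection homotopic to the wedge of the given ones. In particular, boundary connected sums of admissible manifolds are admissible.
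\end{lem}

\begin{proof}
As $(n-4)+2<n-1$, each $P_i$ can be moved off the product of the arc with $\R$. Now join them by a band. Either relative orientation can be obtained, by first reflecting one summand in $\R$.
\end{proof}

\begin{rem} \label{rem:push}
Suppose that $N$ is a boundary connected sum of manifolds $S^j\times D^r$ with $r\geq2$. Then $N=N'\times I$, and we may assume that the framed section misses $N'\times\{0\}$. So $\Gamma$ can be isotoped into any collar of $\partial Q$. Equivalently, any compact subset of $\Int Q$ can be isotoped off $\Gamma$.
\end{rem}

\begin{lem} \label{lem:pairs}
If $E$ is elementary of degree $j+1$, then $(S^j\times D^{n-1-j})\bs E$ is admissible.
\end{lem}

\begin{proof}
Put $r=n-3-j\geq2$ and $N=S^j\times D^r$. Let $\gamma:S^j\to SO(r)$ be equal to $1$ on a disc $\delta$, and let $A$ be the mapping torus of $f(x,y)=(x,\gamma(x)y)$. As framed section take $S^1\times D^{n-4}$, for a disc $D^{n-4}\subseteq\delta\times\partial D^r$.

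Isotope $S^j\times\{0\}$, within $\delta\times D^r$, until it meets $\partial N$ in a small $j$-disc inside $D^{n-4}$. Let $\Delta$ be the complementary $j$-disc of this sphere. It is fixed pointwise by $f$, so
$$S=(S^1\times\Delta)\cup(D^2\times\partial\Delta)$$
is an embedded $(j+1)$-sphere in $Q$, homologous to $S^1\times S^j$. Its normal bundle is obtained from the trivial one by cutting along $\Delta$ and regluing by $\gamma$. So its clutching class is $\pm[\gamma]$, and we can choose $\gamma$ so that $E$ is the tubular neighbourhood of $S$ in $Q\times\R$.

The spheres $S^j\times\{0\}$ and $S$ form a basis of the reduced homology of $Q$. Place them at different levels of $\Int Q\times\R$, join their tubular neighbourhoods by a band, and apply Remark \ref{rem:push}.
\end{proof}

The following pages will account for torsion.

\begin{lem} \label{lem:moore}
Let $n=2m+1$ with $m\geq5$, and let $k\geq2$. There is an $m$-connected admissible hypersurface $P_k\subseteq S^n$ with
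$$S^n\setminus P_k\simeq(S^{m-2}\cup_ke^{m-1})\vee S^{m-2}\vee S^{m-1}.$$
\end{lem}

\begin{proof}
Write $S^{2m-2}=U\cup N$ in the standard way, where $U$ and $N$ are the boundary connected sums of two copies of $S^{m-4}\times D^{m+2}$ and of $S^{m+1}\times D^{m-3}$, respectively. Sliding one handle of $U$ over the other $k$ times gives an orientation preserving diffeomorphism of $U$ which acts on $H_{m-4}(U)$ by $\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$.

Regard $U$ as a subset of $\R^{2m-2}$. Twisting the handles by elements of the stable group $\pi_{m-4}(SO(m+2))$, we make the differential of the diffeomorphism null-homotopic. By (C), it then extends to a diffeomorphism of $S^{2m-2}$ isotopic to the identity. Let $A\subseteq S^1\times S^{2m-2}$ be the mapping torus of the restriction to $N$. By Alexander duality and the Wang sequence, the nonzero homology of $A$ in degrees at least two is $H_{m+1}=\Z\oplus\Z/k$ and $H_{m+2}=\Z$.

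Push a section of $\partial A\to S^1$ slightly out of $A$ and perform surgery on it. We obtain $S^{2m-1}$, and in it the section bounds a disc outside $A$. Thus $Q\subseteq S^{2m-1}$, for the framing given by this disc. By Remark \ref{rem:push}, $P_k=Q\times I\subseteq S^n$ is admissible. Its complement is simply connected, with reduced homology $\Z\oplus\Z/k$ in degree $m-2$ and $\Z$ in degree $m-1$. This determines its homotopy type.
\end{proof}

We come to the main construction. It uses a round handle, in the sense of \cite{Asi}.

\begin{thm} \label{thm:key}
Let $M$ be a closed manifold of dimension $n\geq7$ with page $P=P'\bs(S^3\times D^{n-4})$, where $P'$ is admissible. Then $M$ has a transverse pair.
\end{thm}

\begin{proof}
Let $A$ be the sum of a fibred piece for $P'$ and of $S^1\times S^2\times D^{n-5}$. The latter is the piece of Lemma \ref{lem:pairs} for $j=2$ and $\gamma=1$. Let $w\in H_2(Q)$ be the class of its factor $S^2$. By Lemmas \ref{lem:sum} and \ref{lem:pairs}, we have $P\subseteq(\Int Q\setminus\Gamma)\times\R$ and, through the projection,
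\begin{equation} \label{e:w}
H_*(Q)=H_*(P)\oplus\Z w .
\end{equation}

\emph{Step 1: a bundle over the circle with fibre $Q$.}
The boundary of $A$ contains $S^1\times U$, where $U\subseteq S^2\times S^{n-6}$ is the product of $S^2$ and an open disc. As $n\geq7$, the manifold $U$ is parallelizable. After a fibrewise isotopy, the framed section is $S^1\times\{x_0\}$, with $x_0\in U$ and with constant framing.

Choose $\mu:S^1\times S^1\to U$, of degree one onto the two-sphere through $x_0$, with $\mu(1,v)=x_0$ for all $v$. Then $c_u(v)=(v,\mu(u,v))$, $u\in S^1$, is a loop of sections of $\partial A\to S^1$. A parallelization of $U$ frames all of them, and $c_1$ is the given framed section. Attach a $2$-handle to each $\{u\}\times A$ along $c_u$. This gives a bundle $q:\Qc\to S^1$ which contains $S^1\times A$ and has $q^{-1}(1)=Q$. The torus $c:S^1\times S^1\to A$ represents $\pm w$.

\emph{Step 2: a manifold with a transverse pair.}
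Let $\tau:\Qc\to I$ be positive in the interior and equal, near $\partial\Qc$, to the coordinate of a fibrewise collar. Put
$$W_1=\{(y,z)\in\Qc\times\C:\ |z|^2\leq\tau(y)\}.$$
On $\partial W_1$ the maps $p_0=q(y)$ and $p_1=z/|z|$ form a transverse pair, with $B_0=\emptyset$ and $B_1=\partial\Qc\times\{0\}$. We identify $\partial W_1\setminus B_1$ with $\Int\Qc\times S^1$.

Let $A'\subseteq\Int A$ be the complement of an open fibrewise collar. Choose $\sigma:A'\to I$ in the same way as $\tau$, and put
$$Z=\{(x,s)\in A'\times\R:\ s^2\leq\sigma(x)\}\cong A\times I.$$
For small $\varepsilon>0$, embed $S^1\times Z$ in $\Int\Qc\times S^1$ by
$$(u,x,s)\longmapsto\bigl((u,x),\,b(x)e^{i\varepsilon s}\bigr).$$
On the image, $p_0=u$, and $p_1=b(x)e^{i\varepsilon s}$ does not depend on $u$. The function $b(x)e^{i\varepsilon s}$ is a submersion on $\partial Z$ when $\varepsilon=0$, and hence when $\varepsilon$ is small.

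Let $W=W_1\cup_{S^1\times Z}(D^2\times Z)$. Its boundary $M_0$ is obtained from $\partial W_1$ by replacing $S^1\times Z$ with $D^2\times\partial Z$. On this last set define $p_0(\zeta,x,s)=\zeta/|\zeta|$ and $p_1(\zeta,x,s)=b(x)e^{i\varepsilon s}$. Both extensions are smooth if we glue by means of an exterior collar of $\partial Z$ along whose rays $p_1$ is constant. So $M_0$ has a transverse pair, with $B_0=\{0\}\times\partial Z$.

\emph{Step 3: the position of $P$.}
Remove from $Q$ a thin open collar and a thin open regular neighbourhood of $\Gamma$. What remains is a compact manifold $V$ with $P\subseteq\Int V\times\R$. It is simply connected, because $\Gamma$ has codimension at least three. After an ambient isotopy of $\Int Q$, applied to $V$ and $P$, we may assume that $V$ misses $A'\cap b^{-1}(1)$.

Choose $\varepsilon$ in Step 2 so small that $V$ misses $A'\cap b^{-1}(e^{is})$ for all $|s|\leq2\varepsilon$. Then
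$$V\times\{e^{is}:|s|\leq\varepsilon\}\subseteq\Int Q\times S^1$$
is disjoint from $S^1\times Z$. It is therefore a hypersurface of $M_0$ as in Proposition \ref{prop:reglue}. After rescaling $\R$, it contains $P$ in its interior.

\emph{Step 4: identification of $M_0$.}
The projections $W_1\to\Qc$ and $Z\to A$ are homotopy equivalences. Hence
$$W\simeq\Qc\cup_{S^1\times A}(D^2\times A)\simeq A\cup_c(S^1\times D^2)\simeq Q\cup e^3,$$
and the boundary of the $3$-cell is $\pm w$. So $W$ is simply connected and, by \eqref{e:w}, $H_*(W,P)=0$.

The page of $p_0$ in $M_0$ is the complement of $Z$ in the simply connected manifold $\partial(Q\times D^2)$. As $Z$ has handles of index at most $n-4$, this complement is simply connected. Therefore so is $M_0$.

Apply Lemma \ref{lem:h}(i) to $W$ and a bicollar of $P$ in $M_0$. It identifies $M_0$ with $\partial(P\times D^2)$ so that $P$ corresponds to $P\times\{1\}$. Thus $M$ is obtained from $M_0$ by cutting along $P$ and regluing by a diffeomorphism equal to the identity near $\partial P$. Extend this diffeomorphism by the identity to $V\times[-\varepsilon,\varepsilon]$ and apply Proposition \ref{prop:reglue}.
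\end{proof}

\begin{cor} \label{cor:seven}
Every homotopy seven-sphere has a transverse pair.
\end{cor}

\begin{proof}
By Corollary \ref{cor:A1} it has the page $S^3\times D^3$. Take $P'$ to be a disc.
\end{proof}

\section{Fibred thickenings} \label{s:thick}

In this section $M$ is closed and simply connected, of dimension $n=2m+1$, where $m\geq5$ is odd. Our aim is the following statement.

\begin{prop} \label{prop:low}
There are an admissible $m$-handlebody $P$ with zero intersection form, a homotopy equivalence $P\simeq K\vee Y$ with $K$ a finite complex of dimension at most $m$, and an $m$-connected map $\kappa:K\to M$, such that:

{\rm (i)} $Y$ is a finite wedge of spheres $S^a$, $3\leq a\leq m-1$, and of Moore spaces $S^{m-2}\cup_ke^{m-1}$;

{\rm (ii)} $TP$ is stably the pull-back of $TM$ by the collapse $K\vee Y\to K$ followed by $\kappa$.
\end{prop}

The proof rests on two lemmas. Put $\Lambda=\Z[t,t^{-1}]$. A finitely generated $\Lambda$-module is finitely generated over $\Z$ if and only if it is annihilated by a polynomial whose leading and constant coefficients are $\pm1$. Call a finite complex \emph{tame} if its fundamental group is $\Z$ and the homology of its universal cover is finitely generated over $\Z$. By Serre's theorem, the homotopy groups of a tame complex are finitely generated.

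\begin{lem} \label{lem:tame}
Let $L$ be a finite complex of dimension at most $k$, with one $0$-cell and no $1$-cells. There is a tame complex $X_L\supseteq S^1\vee L$, of dimension at most $k+1$ and with $\pi_1$ generated by $S^1$, such that:

{\rm (i)} the inclusion $S^1\vee L\to S^1\times L$ extends to $X_L$;

{\rm (ii)} $X_L\cup_{S^1}D^2\simeq L\vee Y_0$ relative to $L$, where $Y_0$ is a wedge of spheres of dimensions between $3$ and $k+1$.
\end{lem}

\begin{proof}
For a point take $S^1$. We add the cells of $L$ in order of dimension. Suppose that $X_L$ is constructed and that a cell $e$ of dimension $j$ is attached to $L$. Put $X'=X_L\cup e$.

We claim that there is $\psi\in\pi_j(X')$ whose image in $H_j(\widetilde X',\widetilde X_L)=\Lambda e$ is $p(t)e$, where the leading and constant coefficients of $p$ are $\pm1$. If $j=2$, then $e$ is a sphere and $p=1$ will do. If $j\geq3$, choose $p$ annihilating the finitely generated group $\pi_{j-1}(X_L)$. Then $p(t)e\in\pi_j(X',X_L)$ has zero boundary, so it lifts to $\pi_j(X')$.

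Let $X_{L\cup e}$ be $X'$ with a $(j+1)$-cell attached along $(t-1)\psi$. The homology of its universal cover relative to $\widetilde X_L$ is $\Lambda/((t-1)p)$, so it is tame. The element $t$ acts trivially on the homotopy groups of $S^1\times(L\cup e)$ and of $X'\cup_{S^1}D^2$. So $(t-1)\psi$ vanishes in both spaces, and this gives (i) and (ii).
\end{proof}

The second lemma lowers the dimension in (B) by one. It depends on the parity of $m$.

\begin{lem} \label{lem:thick}
Let $K$ be a finite complex of dimension at most $m$, with one $0$-cell and no $1$-cells, and let $\xi$ be a stable vector bundle on $K$. Then $K$ is homotopy equivalent to an $m$-handlebody of dimension $2m-1$ with stable tangent bundle $\xi$.
\end{lem}

\begin{proof}
Put $q=m-1$, which is even. By (B), realize the $q$-skeleton of $K$, together with $\xi$, by a $q$-handlebody $U'$ of dimension $2q$. Put $U=U'\times I$. Let $G$ be the intersection form on the free group $H=H_q(U')$. By Wu's formula, $G(x,x)\equiv\langle v_q(\xi),x\rangle\pmod2$.

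Let $\varphi_l\in\pi_q(U')$ be the attaching classes of the $m$-cells. After a change of basis of these cells, there are a basis $(a_l)$ of $H$ and integers $k_l$ such that $\varphi_l$ is homologous to $k_la_l$ for $l\leq s$ and to zero for $l>s$. The class $v_q(\xi)$ is defined on $K$, where $\varphi_l$ bounds. Hence $k_lG(a_l,a_l)$ is even.

Define $\beta_l\in\operatorname{Hom}(H,\Z)$ to be zero for $l>s$. For $l\leq s$ put
$$\beta_l(a_i)=\begin{cases}0,&i<l,\\ -\tfrac12k_lG(a_l,a_l),&i=l,\\ -k_lG(a_l,a_i),&i>l.\end{cases}$$
Then, for all $l$ and $i$,
\begin{equation} \label{e:iso}
G(\varphi_l,\varphi_i)+\beta_l(\varphi_i)+\beta_i(\varphi_l)=0.
\end{equation}
The belt spheres of the $q$-handles of $U$ are null-homotopic in $U$ and span an isotropic subgroup of $H_q(\partial U)$. By intersection with $H_q(U'\times\{1\})$, their linear combinations realize every element of $\operatorname{Hom}(H,\Z)$. Add to $\varphi_l\in\pi_q(U'\times\{1\})$ a combination realizing $\beta_l$. By \eqref{e:iso}, we obtain lifts of the $\varphi_l$ to $\pi_q(\partial U)$ with all intersection numbers zero.

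The Whitney trick represents these lifts by disjoint embedded spheres. Their normal bundles are stably trivial, since $\xi$ extends over the cells, and they have Euler number zero. As $q$ is even, they are trivial, and $\pi_q(SO(q))\to\pi_q(SO)$ is onto (see \cite{KM}). So we can attach $m$-handles along these spheres with framings for which the stable isomorphism $TU\cong\xi$ extends.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
\emph{Step 1: a tame complex.}
Let $L$ be the $(m-2)$-skeleton of a finite model of $M$ with one $0$-cell and no $1$-cells. The homotopy fibre $\Phi$ of $L\to M$ is $(m-3)$-connected and of finite type. Choose an $(m-1)$-connected map $C\to\Phi$, where $C$ has finitely many cells, of dimensions $m-2$ and $m-1$ apart from the base point. Then $C$ is, up to homotopy, a wedge of spheres and Moore spaces as in (i). In particular, it is a double suspension.

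Let $g:C\to L$ be the induced map, and put $K=L\cup_g\operatorname{Cone}(C)$. The homotopy fibre of $L\cup\operatorname{Cone}(\Phi)\to M$ is the join $\Phi*\Omega M$ \cite{Gan}, which is $(m-1)$-connected. It follows that the natural map $K\to M$ is $m$-connected.

Take $X_L$ from Lemma \ref{lem:tame}, let $\iota:C\to X_L\vee C$ be the inclusion, and put
$$X=(X_L\vee C)\cup_{g+(t-1)\iota}\operatorname{Cone}(C).$$
This complex has dimension at most $m$. As $(t-1)\iota$ vanishes when $S^1$ is filled in,
\begin{equation} \label{e:split}
X\cup_{S^1}D^2\simeq K\vee Y,\qquad Y=C\vee Y_0 .
\end{equation}
The chain complex of $(\widetilde X,\widetilde X_L)$ is the mapping cone of $t-1$ on the reduced chains of $C$ tensored with $\Lambda$. Hence the inclusion
\begin{equation} \label{e:cover}
\widetilde X_L\vee C\longrightarrow\widetilde X
\end{equation}
is a homotopy equivalence, and $X$ is tame.

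Map $X_L$ to $S^1\times L$ as in Lemma \ref{lem:tame}(i), and map $C$ to the base point. This takes $g+(t-1)\iota$ to $g$, so it extends over the cone to a map
\begin{equation} \label{e:XT}
X\longrightarrow(S^1\times L)\cup_LK .
\end{equation}
The map is bijective on $\pi_1$ and onto on $\pi_2$, that is, it is $2$-connected.

\emph{Step 2: a fibred piece.}
Let $V\simeq K$ be given by Lemma \ref{lem:thick}, with $\xi$ the pull-back of $TM$. By (B), realize $(L,\xi|_L)$ by an $(m-2)$-handlebody $R$ of dimension $2m-3$. The pair $(V,\partial V)$ is $(m-2)$-connected. So, by (C), the inclusion $L\subseteq K$ is realized by an embedding $R\times I\subseteq\partial V$.

Glue $R\times D^2$ to $V$ along $R\times I$, regarding $I$ as an arc of $\partial D^2$. The result $V^+$ is diffeomorphic to $V$. Removing the product of $R$ and a small open disc about $0$ leaves a manifold $T\subseteq V^+$ with the homotopy type of the target of \eqref{e:XT}. Now (D), with $k=m$ and $D=2m-1$, gives $A\subseteq\Int T$ with $A\simeq X$ and $\pi_1(\partial A)=\pi_1(A)=\Z$.

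By duality, $H_*(\widetilde A,\partial\widetilde A)\cong H^{2m-1-*}(A;\Lambda)$. By the universal coefficient spectral sequence, these modules are annihilated by a polynomial with extreme coefficients $\pm1$. So $\partial A$ is tame, as well as $A$. Applying (E) first to $\partial A$ and then to $A$, we obtain a bundle projection $A\to S^1$. Its fibre $N$ and the boundary $\partial N$ are simply connected, and $N\simeq\widetilde X$. By \eqref{e:cover} and (A), $N$ is an $(m-1)$-handlebody. Let $\Gamma$ be a spine of dimension at most $m-1$. By \eqref{e:cover} and the definition of \eqref{e:XT},
\begin{equation} \label{e:factor}
\text{the inclusion }\Gamma\to V^+\text{ factors through }L\text{, up to homotopy.}
\end{equation}

As $A$ has handles of index at most $m$, the manifold $V^+\setminus\Int A$ is simply connected. A section of $\partial A\to S^1$ therefore bounds an embedded disc in it. With the framing given by this disc, $A$ is a fibred piece and $Q\subseteq\Int V^+$.

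By \eqref{e:split}, $Q\simeq K\vee Y$. The composite $K\to Q\to V^+\simeq K$ is the identity on $L$ and on $H_*(K,L)$, so it is a homotopy equivalence. Since $Y$ is a suspension, we can subtract from its inclusion into $Q$ a map which factors through $K$, so that $Y\to V^+$ becomes null-homotopic. This changes the splitting $Q\simeq K\vee Y$ by a self-equivalence. Let $\kappa$ be the composite $K\to Q\to V^+\to M$. It is $m$-connected, and (ii) holds for $TQ$.

\emph{Step 3: avoiding the spine.}
We claim that the equivalence $K\vee Y\to\Int Q$ can be deformed into $\Int Q\setminus\Gamma$. This complement is simply connected, the pair $(Q,Q\setminus\Gamma)$ is $(m-1)$-connected, and
$$\pi_m(Q,Q\setminus\Gamma)=H_m(Q,Q\setminus\Gamma)=H^{m-1}(\Gamma).$$
As $\dim(K\vee Y)\leq m$, there is a single obstruction, and it lies in
$$H^m\bigl(K\vee Y;H^{m-1}(\Gamma)\bigr)=H^{2m-1}\bigl((K\vee Y)\times\Gamma\bigr).$$
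It is represented by the intersection numbers of the $m$-cells of $K\vee Y$ with the $(m-1)$-cells of $\Gamma$. These can be computed in $V^+$. So, up to sign, the obstruction is the pull-back of the class in $H^{2m-1}(V^+\times V^+)$ dual to the diagonal. By \eqref{e:factor}, this pull-back factors through $H^{2m-1}((K\vee Y)\times L)$. That group is zero, as $\dim L\leq m-2$, and the claim follows.

Finally, apply (D), with $k=m$ and $D=2m$, to the resulting $1$-connected map $K\vee Y\to(\Int Q\setminus\Gamma)\times\R$. We obtain a submanifold $P$ for which $P\to Q$ is a homotopy equivalence. It is an $m$-handlebody by (A), and so it is admissible. Its stable tangent bundle is pulled back from $Q$. Its intersection form vanishes, since any two cycles can be separated by a translation in $\R$.
\end{proof}

\section{Simply connected manifolds} \label{s:main}

\begin{thm} \label{thm:main}
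Let $M$ be either a closed simply connected manifold of dimension $n\equiv3\pmod4$, $n\geq11$, or a homotopy seven-sphere. Then $M$ carries a transversely holomorphic foliation of complex codimension one, with trivial normal bundle.

More precisely, there are functions $f_0,f_1:M\to\C$ such that $f_1\,df_0-\lambda f_0\,df_1$ defines such a foliation for every $\lambda\in\C\setminus\R$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:pair}, it is enough to find a transverse pair. In view of Corollary \ref{cor:seven}, let $n=2m+1$ with $m\geq5$ odd. We shall construct a page to which Theorem \ref{thm:key} applies.

\emph{Step 1: a page made of admissible and elementary summands.}
Take $P\simeq K\vee Y$ and $\kappa$ from Proposition \ref{prop:low}. In disjoint balls of $M$ place the following hypersurfaces:

\quad$\bullet$ an unknotted $S^{n-1-a}\times D^a$, for each sphere $S^a$ of $Y$;

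\quad$\bullet$ the manifold $P_k$ of Lemma \ref{lem:moore}, for each summand $S^{m-2}\cup_ke^{m-1}$ of $Y$.

All of them are $m$-connected, and each is elementary or admissible. Their complement $M'$ is the connected sum of $M$ with their complements in $S^n$. Hence there is an $m$-connected map
$$K\vee Y\vee Y'\longrightarrow M',$$
where $Y'$ has one summand $S^{m-2}\vee S^{m-1}$ for each $P_k$. Its composite with $M'\subseteq M$ is homotopic to $\kappa$ on $K$ and to a constant on $Y\vee Y'$.

Let $P'$ be the boundary connected sum of $P$ and of one copy of $S^a\times D^{n-1-a}$ for each sphere $S^a$ of $Y'$. It is an $m$-handlebody homotopy equivalent to $K\vee Y\vee Y'$. By Proposition \ref{prop:low}(ii) and (C), the above map is realized by an embedding $P'\times I\subseteq M'$. Join $P'$ by bands to the hypersurfaces in the balls, and call the result $P''$.

The inclusion $M\setminus P''\to M'$ is $m$-connected, by general position. So is $P'\to P''$, because the added summands are $m$-connected. Therefore both push-offs $P''\to M\setminus P''$ induce isomorphisms on $\pi_j$ for $j\leq m-1$. Also, $H_m(P'')=H_m(P)$ has zero intersection form. Proposition \ref{prop:complete} and Lemma \ref{lem:sum} now show that $M$ has a page $P_{\rm ad}\bs P_{\rm el}$, where $P_{\rm ad}$ is admissible and $P_{\rm el}$ is a boundary connected sum of elementary manifolds.

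\emph{Step 2: pairing the elementary summands.}
Let $c_a$, $3\leq a\leq n-4$, be the number of summands of $P_{\rm el}$ of degree $a$. We are free to add pages of $S^n$. The page of Corollary \ref{cor:A1} changes $\sum(-1)^ac_a$ by $-1$, and the page $P_{4,n-5}$ of Example \ref{exm:hopf} changes it by $2$. So we may assume that $\sum(-1)^ac_a=-1$. Define integers $d_a$ by $d_2=1$ and
$$c_a=d_{a-1}+d_a\qquad(3\leq a\leq n-4).$$
Our assumption says that $d_{n-4}=0$.

For an integer $r>0$, add $r$ copies of $P_{3,n-4}$, $r$ copies of $P_{m,m}$, and $2r$ copies of $P_{a,n-1-a}$ for each $4\leq a<m$. This increases $(c_3,\dots,c_{n-4})$ by $(r,2r,\dots,2r,r)$. So it increases each of $d_3,\dots,d_{n-5}$ by $r$, and leaves $d_2$ and $d_{n-4}$ unchanged. All the new summands are trivial bundles. Thus, for $r$ large and $4\leq a\leq n-4$, the number $d_{a-1}$ is at least the number of nontrivial summands of degree $a$. In degree three all the summands are trivial.

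We can therefore set aside one summand $S^3\times D^{n-4}$ and arrange all the others in pairs, as follows. For each $3\leq j\leq n-5$ there are $d_j$ pairs, each formed of a trivial summand of degree $j$ and a summand of degree $j+1$. Every pair is admissible, by Lemma \ref{lem:pairs}. By Lemma \ref{lem:sum}, our page is the boundary connected sum of an admissible manifold and $S^3\times D^{n-4}$. Theorem \ref{thm:key} now gives a transverse pair on $M$.
\end{proof}

\begin{cor} \label{cor:spheres}
For $n\geq3$, the sphere $S^n$ carries a transversely holomorphic foliation of complex codimension one if and only if $n\equiv3\pmod4$.
\end{cor}

\begin{proof}
As $H^2(S^n)=0$, the normal bundle of such a foliation is trivial. So $S^n$ has two independent vector fields, which forces $n\equiv3\pmod4$ \cite{SW}. Conversely, use the Hopf fibration for $n=3$ and Theorem \ref{thm:main} for $n\geq7$.
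\end{proof}

\begin{rem}
1) For $r\geq4$ even, Corollary \ref{cor:spheres} shows that the question of Ito and Sc\'ardua \cite{IS} cannot be answered by excluding transversely holomorphic foliations on $S^{2r-1}$. We do not claim that our foliations extend holomorphically to a neighbourhood of the sphere in $\C^r$.

2) Theorem \ref{thm:main} does not cover general simply connected seven-manifolds, nor dimensions other than $4k+3$. Theorem \ref{thm:key} holds for all $n\geq7$. The restrictions arise in the construction of the page, where we use that $m$ is odd and at least five.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Asi}
D.~Asimov, Round handles and non-singular Morse--Smale flows, \textit{Ann. of Math.}, {\bf 102} (1975) 41--54.

\bibitem{Asu}
T.~Asuke, On existence and quasiconformal deformations of transversely holomorphic foliations, \textit{RIMS K\^oky\^uroku}, {\bf 1447} (2005).

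\bibitem{BL}
W.~Browder, J.~Levine, Fibering manifolds over a circle, \textit{Comment. Math. Helv.}, {\bf 40} (1966) 153--160.

\bibitem{Bru}
M.~Brunella, On transversely holomorphic flows I, \textit{Invent. Math.}, {\bf 126} (1996) 265--279.

\bibitem{Bru-stab}
M.~Brunella, A global stability theorem for transversely holomorphic foliations, \textit{Ann. Global Anal. Geom.}, {\bf 15} (1997) 179--186.

\bibitem{Cer}
J.~Cerf, La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie, \textit{Publ. Math. IH\'ES}, {\bf 39} (1970) 5--173.

\bibitem{CN}
H.~Chen, X.~Nie, Odd type generalized complex structures on 4-manifolds, arXiv:1210.0953.

\bibitem{Dur}
A.~H.~Durfee, Foliations of odd-dimensional spheres, \textit{Ann. of Math.}, {\bf 96} (1972) 407--411.

\bibitem{Gan}
T.~Ganea, A generalization of the homology and homotopy suspension, \textit{Comment. Math. Helv.}, {\bf 39} (1965) 295--322.

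\bibitem{Ghy}
\'E.~Ghys, On transversely holomorphic flows II, \textit{Invent. Math.}, {\bf 126} (1996) 281--286.

\bibitem{Hir}
M.~W.~Hirsch, Immersions of manifolds, \textit{Trans. Amer. Math. Soc.}, {\bf 93} (1959) 242--276.

\bibitem{IS}
T.~Ito, B.~Sc\'ardua, A non-existence theorem for Morse type holomorphic foliations of codimension one transverse to spheres, arXiv:0811.1818.

\bibitem{KM}
M.~A.~Kervaire, J.~W.~Milnor, Groups of homotopy spheres I, \textit{Ann. of Math.}, {\bf 77} (1963) 504--537.

\bibitem{Law}
H.~B.~Lawson, Codimension-one foliations of spheres, \textit{Ann. of Math.}, {\bf 94} (1971) 494--503.

\bibitem{Nir}
L.~Nirenberg, A complex Frobenius theorem, \textit{Seminars on analytic functions}, I, Institute for Advanced Study, Princeton, 1957, 172--189.

\bibitem{OP}
L.~Ornea, R.~Pantilie, On holomorphic maps and generalized complex geometry, \textit{J. Geom. Phys.}, {\bf 61} (2011) 1502--1515.

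\bibitem{Qui}
F.~Quinn, Open book decompositions, and the bordism of automorphisms, \textit{Topology}, {\bf 18} (1979) 55--73.

\bibitem{Rol}
D.~Rolfsen, \textit{Knots and links}, Publish or Perish, Berkeley, 1976.

\bibitem{Sma}
S.~Smale, On the structure of manifolds, \textit{Amer. J. Math.}, {\bf 84} (1962) 387--399.

\bibitem{SW}
N.~E.~Steenrod, J.~H.~C.~Whitehead, Vector fields on the $n$-sphere, \textit{Proc. Nat. Acad. Sci. U.S.A.}, {\bf 37} (1951) 58--63.

\bibitem{Tam}
I.~Tamura, Every odd dimensional homotopy sphere has a foliation of codimension one, \textit{Comment. Math. Helv.}, {\bf 47} (1972) 164--170.

\bibitem{Tho}
E.~Thomas, Vector fields on manifolds, \textit{Bull. Amer. Math. Soc.}, {\bf 75} (1969) 643--683.

\bibitem{Thu}
W.~Thurston, The theory of foliations of codimension greater than one, \textit{Comment. Math. Helv.}, {\bf 49} (1974) 214--231.

\bibitem{Wal}
C.~T.~C.~Wall, Classification problems in differential topology IV. Thickenings, \textit{Topology}, {\bf 5} (1966) 73--94.

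\bibitem{Win}
H.~E.~Winkelnkemper, Manifolds as open books, \textit{Bull. Amer. Math. Soc.}, {\bf 79} (1973) 45--51.

\end{thebibliography}

\end{document}
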